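\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}
\font\cyr=wncyr10
\newcommand{\Sha}{\hbox{\cyr X}}
\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BC}{\mathbb{C}}\newcommand{\BF}{\mathbb{F}}\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}\newcommand{\CB}{\mathcal{B}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}\newcommand{\CL}{\mathcal{L}}\newcommand{\CV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Cl}{\mathrm{Cl}}\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ord}{\mathrm{ord}}\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Flow}{F_{\mathrm{low}}}\newcommand{\Fmid}{F_{\mathrm{mid}}}
\newcommand{\Ftop}{F_{\mathrm{top}}}\newcommand{\Famb}{F_{\mathrm{amb}}}
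\newcommand{\Fsp}{F_{\mathrm{sp}}}
\newcommand{\wh}{\widehat}\newcommand{\ov}{\overline}
\newcommand{\psum}{\sideset{}{^{*}}\sum}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Tate--Shafarevich groups of class group twists of large order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a non-CM elliptic curve $E/\BQ$. Let $K$ run over the imaginary quadratic fields, unramified at the bad primes, over which $E$ has root number $-1$. For almost all $K$, we prove that all but $o(h_K)$ of the class group characters $\chi$ of order close to $h_K$ give a twist of analytic and algebraic rank one with finite Tate--Shafarevich group. Thus the horizontal analogue of Mazur's conjecture on Heegner points, which asks this for $100\%$ of all $\chi$, holds for almost all $K$ as soon as class groups are as close to cyclic as expected. In particular, it follows from Soundararajan's conjecture on the number of fields with a given class number.

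With no hypothesis on the class group, we obtain $h_K/(\log|D_K|)^{12}$ such characters of maximal order for almost all $K$. Under the Heegner hypothesis, we also show that the $p$-parts of these Tate--Shafarevich groups are mostly trivial, for all but $(\log|D_K|)^{O(1)}$ primes $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Finiteness of the Tate--Shafarevich group of a twist of an elliptic curve is at present within reach only when the $L$-function vanishes to order at most one. To understand these groups in a family, one therefore needs minimal vanishing for almost every member. In the vertical direction, an imaginary quadratic field is fixed and the conductor of the twist is a growing prime power. There the required statement is Mazur's conjecture, proved by Cornut and Vatsal (\cite{Co}, \cite{Va}).

In the horizontal direction, the twists are unramified and the field varies. Burungale, Hida and Tian (\cite{BHT}) began the study of Tate--Shafarevich groups in this family. For a fixed prime $p$ and under mild hypotheses, they find $\gg(\log|D_K|)^{1-\epsilon}$ class group characters for which the group is finite with trivial $p$-part. They suggest that the underlying non-vanishing holds for $\gg h_K^{1-\epsilon}$ characters (\cite[Rem.~2.8 and 3.10]{BHT}). Here $D_K$ is the discriminant and $h_K=|D_K|^{1/2+o(1)}$ is the class number.

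To state our results, let $E/\BQ$ be a non-CM elliptic curve of conductor $N$. For an imaginary quadratic field $K$, write $\Cl_K$ for its class group, $H_K$ for its Hilbert class field and $\eta_K$ for its quadratic character. For $\chi\in\wh{\Cl}_K$ and a $\BZ[\Cl_K]$-module $M$, write $M^\chi$ for the $\chi$-eigenspace in $M\otimes\BZ[\chi]$. For each prime $p$ we fix an embedding $\ov\BQ\hookrightarrow\BC_p$, which singles out a prime $\fp_\chi$ of $\BZ[\chi]$. Put
$$
\Theta=\{K \mid (D_K,N)=1,\ \eta_K(N)=1\}.
$$
For $K\in\Theta$, every $L(s,E,\chi)$ with $\chi\in\wh{\Cl}_K$ has root number $-1$.

\begin{defn}
A character $\chi\in\wh{\Cl}_K$ is \emph{minimal} if
$$
\ord_{s=1}L(s,E,\chi)=\rank_{\BZ[\chi]}E(H_K)^\chi=1
$$
and $\Sha(E/H_K)^\chi$ is finite. It is \emph{$p$-minimal} if, in addition, $\Sha(E/H_K)^\chi$ has trivial $\fp_\chi$-part.
\end{defn}

The horizontal counterpart of Mazur's conjecture is the following question.
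\begin{itemize}
\item[(Q)] Are $100\%$ of the characters of $\Cl_K$ minimal as $|D_K|\to\infty$?
\end{itemize}

Call a set of imaginary quadratic fields \emph{thin} if it has $O(X(\log X)^{-9/8})$ members with $|D_K|\le X$. A thin set has density zero in $\Theta$, and also among the fields in $\Theta$ of prime discriminant. Our main result is the following.

\begin{thm}\label{main1}
There is a thin set $\CE$, depending only on $E$, such that the following holds for all $K\in\Theta\setminus\CE$.
\begin{enumerate}
\item With at most $h_K(\log|D_K|)^{-1/4}$ exceptions, every $\chi\in\wh{\Cl}_K$ of order at least
$$h_K\exp\big(-(\log|D_K|)^{1/25}\big)$$
is minimal.
\item At least $h_K(\log|D_K|)^{-12}$ characters whose order is the exponent of $\Cl_K$ are minimal.
\end{enumerate}
\end{thm}

Part (1) reduces (Q), for almost all $K$, to a statement in which the elliptic curve plays no role. Call $\Cl_K$ \emph{nearly cyclic} if it has a cyclic subgroup of index at most $\exp((\log|D_K|)^{1/26})$. Let $\CF(h)$ be the number of imaginary quadratic fields of class number $h$.

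\begin{thm}\label{main2}
For $K\in\Theta\setminus\CE$ with nearly cyclic class group,
\begin{equation}\label{density}
\#\big\{\chi\in\wh{\Cl}_K \mid \chi\text{ is minimal}\big\}=h_K\Big(1+O\big((\log|D_K|)^{-1/4}\big)\Big).
\end{equation}
If $\CF(h)\ll h(\log 2h)^{A}$ for some $A$, then \eqref{density} holds for all $K\in\Theta$ outside a thin set.
\end{thm}

Soundararajan conjectures the bound on $\CF(h)$ with $A=1$ (\cite[(C1)]{So}). Near cyclicity of almost all class groups is also what the Cohen--Lenstra heuristics suggest (\cite{CL}). They predict a cyclic odd part for about $97.7\%$ of fields, while genus theory typically contributes only a power of $\log|D_K|$ to the index.

For the $p$-parts we prove the following.

\begin{thm}\label{main3}
Let $K\in\Theta\setminus\CE$, and suppose that every prime dividing $N$ splits in $K$.
\begin{enumerate}
\item For all but $O((\log|D_K|)^{13})$ primes $p$, at least $\frac12h_K(\log|D_K|)^{-12}$ characters are $p$-minimal.
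\item Suppose that $\Cl_K$ is nearly cyclic. Then for all but $O((\log|D_K|)^{5/4})$ primes $p$, the number of $p$-minimal characters is $h_K(1+O((\log|D_K|)^{-1/4}))$.
\end{enumerate}
\end{thm}

\begin{remark}
(1). We do not answer (Q) unconditionally. It is not known that infinitely many class groups are nearly cyclic, or that characters of the order required in Theorem \ref{main1}(1) exist for infinitely many $K$. Theorem \ref{main1}(2) and Theorem \ref{main3}(1) are free of this issue.

(2). Theorem \ref{main3}(1) reaches the order of magnitude suggested in \cite{BHT}. However, the excluded primes depend on $K$, so the problem for a fixed $p$ remains open.

(3). The exponents have not been optimised.
\end{remark}

Let us outline the proof. The vanishing of $L'(1,E,\chi)$ depends only on the Galois orbit of $\chi$. So it suffices to show that $L'(1,E,\chi)$ has positive average over any sufficiently large union of orbits of large order. The approximate functional equation expresses the derivative as a sum over ideals of norm up to about $|D_K|$. We cut this sum at $e^T$ and near $|D_K|e^{-T}$, where $T$ is a small power of $\log|D_K|$.
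\begin{itemize}
\item In the lowest range, the ambiguous ideals give a positive main term of size about $\log|D_K|$. The remaining ideals are sparse in every subgroup of $\Cl_K$, so Galois averaging makes them negligible.
\item In the middle range, each ideal class receives a very small contribution. The average over a large Galois orbit involves essentially only a few classes.
\item In the top range, we know no useful bound for individual classes. We show instead that the whole range has mean square $T^{O(1)}$ on average over $K$. It is therefore too small to cancel the main term for many characters.
\end{itemize}
The last step requires a mean square estimate which loses no large power of $\log|D_K|$, at the full length of the approximate functional equation. This is Proposition \ref{ms}. Its proof uses positivity to replace the Hecke eigenvalues by the indicator function of $0$. The estimate then follows because a non-zero binary quadratic form has at most two zeros on the projective line. The factor $\log|D_K|$ in the main term is essential here, and for this reason we do not treat root number $+1$.

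The closest earlier results are the lower bounds $|D_K|^{\delta}$, with $\delta>0$ small, for the number of non-vanishing twists. They are due to Michel--Venkatesh (\cite{MV}) for root number $+1$ and Templier (\cite{Te}) for root number $-1$, and they involve no average over $K$. Burungale--Tian (\cite{BT}) treat CM fields qualitatively. Our main term comes from the same computation as the first moments in \cite{RV} and \cite{Te}. Averages over both $K$ and $\chi$ occur in Fouvry--Iwaniec (\cite{FI}).

The use of Galois averages goes back to Rohrlich (\cite{Ro}), and Van Order considers them for ring class characters (\cite{VO}). The model for Theorem \ref{main1}(1) is Chinta's theorem on Dirichlet characters of large order (\cite{Ch}; see \cite{PT} for recent developments). Shortening the approximate functional equation and bounding the tail in mean is a device of Soundararajan--Young (\cite{SY}). The positivity argument is an instance of the Hardy--Littlewood majorant principle (\cite[Ch.~7]{Mo2}). Lemma \ref{runs} elaborates the classical observation that a small split prime has large order in $\Cl_K$ (\cite{BK}).

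Section 2 contains the estimates for binary quadratic forms. Section 3 proves the non-vanishing of Galois averages. Section 4 supplies the link with Tate--Shafarevich groups, and Section 5 deduces the theorems above.

\section*{Notation}

We write $D=|D_K|$, $h=h_K$ and $\eta=\eta_K$, and always assume $D>4$. Recall that $h\ll\sqrt D\log D$. The divisor function is $\tau$, Euler's function is $\varphi$, and $e(x)=e^{2\pi ix}$. A superscript $(N)$ removes the Euler factors at primes dividing $N$. Implied constants may depend on $E$. The letter $B$ denotes an absolute constant which may change from line to line.

For $F:\Cl_K\to\BC$, put $\wh F(\chi)=\sum_\sigma F(\sigma)\chi(\sigma)$ and $\|F\|_2^2=\sum_\sigma|F(\sigma)|^2$. Thus $\sum_\chi|\wh F(\chi)|^2=h\|F\|_2^2$.

\section{Binary quadratic forms}

This section gives two estimates for sums over an ideal class. The one in \S2.1 holds for each class, and the one in \S2.2 holds on average.

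\subsection{Setup}

An integral ideal of $K$ is \emph{primitive} if no rational integer greater than $1$ divides it. Sums marked $*$ run over primitive ideals. There are at most $\tau(a)$ ideals of norm $a$.

Let $\BP$ be the set of primitive vectors in $\BZ^2$ up to sign. A class $\sigma\in\Cl_K$ corresponds to an $\mathrm{SL}_2(\BZ)$-class of positive definite forms $Q=(a,b,c)$ of discriminant $-D$. The primitive ideals $\fa\in\sigma$ correspond bijectively to the $v\in\BP$, with $\Nm\fa=Q(v)$.

For any real positive definite form $Q$ of discriminant $-D$,
\begin{equation}\label{count}
\#\{v\in\BP \mid Q(v)\le Y\}\ll 1+Y/\sqrt D.
\end{equation}
Indeed, if the ellipse contains two independent lattice points, then its number of lattice points is at most a constant times its area.

\begin{lem}\label{divisor}
For $\sigma\in\Cl_K$ and $Y\ge1$,
$$
\psum_{\fa\in\sigma,\ \Nm\fa\le Y}\tau(\Nm\fa)\ll\big(Y^{1/4}+Y/\sqrt D\big)(\log 2Y)^B.
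$$
\end{lem}

\begin{proof}
By Landreau's inequality (\cite{La}), $\tau(a)\ll\sum_{d\mid a,\ d\le a^{1/4}}\tau(d)^B$. A primitive ideal $\fa$ is a product of primes of degree one. So if $d\mid\Nm\fa$, then $\fa=\fd\fb$ with $\Nm\fd=d$ and $\fb$ primitive. Given $\fd$, the class of $\fb$ is determined. By \eqref{count}, the sum is
$$
\ll\sum_{d\le Y^{1/4}}\tau(d)^{B}\Big(1+\frac{Y}{d\sqrt D}\Big),
$$
which gives the claim.
\end{proof}

\subsection{Mean square}

The next estimate uses nothing about the coefficients except a uniform bound for their additive twists.

\begin{prop}\label{ms}
Let $X\ge4$ and $Y\ge1$. Let $\alpha:\BZ\to\BC$ be absolutely summable, with
$$
|\wh\alpha(\theta)|\le1\ \text{ for all real }\theta,\qquad\text{where }\wh\alpha(\theta)=\sum_n\alpha(n)e(n\theta).
$$
For each $K$, let $g_K$ be a smooth function supported in $[1/2,2]$ with $|g_K|,|g_K''|\le1$. Then
$$
\sum_{K:\ X<D\le2X}\ \sum_{\sigma\in\Cl_K}\Big|\psum_{\fa\in\sigma}\alpha(\Nm\fa)\,g_K\Big(\frac{\Nm\fa}{Y}\Big)\Big|^2\ll X+\frac{Y^2}{X}.
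$$
\end{prop}

\begin{proof}
\emph{Step 1: choice of representatives.} The reduced form attached to $(K,\sigma)$ has leading coefficient $a\le\sqrt{D/3}<\sqrt X$. Fix a power of two $A$ with $1\le A\le\sqrt X$ and put $C=X/A$. Let $S_A$ be the contribution of the pairs $(K,\sigma)$ with $A\le a<2A$.

Translating $b$ by multiples of $2a$, we see that each such pair is represented by at least $\sqrt X/4A$ forms $Q=(a,b,c)$ with $|b|\le\sqrt X$. For these forms $4ac=b^2+D$ lies in $(X,3X]$, and $b^2<2ac$. Hence $C/8<c\le3C/4$ and $Q(x,y)\asymp Ax^2+Cy^2$.

So there are absolute constants $c_1,c_2>0$ such that $g_K(Q(v)/Y)\neq0$ forces $v$ to lie in
$$
\CV=\{(x,y)\in\BP \mid c_1Y\le Ax^2+Cy^2\le c_2Y\}.
$$
By \eqref{count}, $|\CV|\ll1+Y/\sqrt X$. Since $A\le C$, the set $\CV$ is empty unless $A\le c_2Y$.

\emph{Step 2: completion.} Let $\Delta(u)=\max(0,1-|u|)$. For an arbitrary integral form $Q=(a,b,c)$, definite or not, put
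$$
\Omega(Q)=\Delta\Big(\frac a{4A}\Big)\Delta\Big(\frac b{4\sqrt X}\Big)\Delta\Big(\frac c{4C}\Big).
$$
This is at least $1/4$ on the forms chosen in Step 1.

The Fourier transform of $g_K$ is $O((1+\xi^2)^{-1})$, uniformly in $K$. Fourier inversion and the Cauchy--Schwarz inequality therefore give
$$
S_A\ll\frac A{\sqrt X}\,\sup_{\xi}\sum_Q\Omega(Q)\Big|\sum_{v\in\CV}\alpha_\xi(Q(v))\Big|^2,\qquad\alpha_\xi(n)=\alpha(n)e(\xi n/Y).
$$
Here $Q$ runs over all integral forms, and $|\wh\alpha_\xi|\le1$.

\emph{Step 3: positivity.} For $v,v'\in\CV$, we have
$$
\sum_Q\Omega(Q)\alpha_\xi(Q(v))\ov{\alpha_\xi(Q(v'))}
=\int_0^1\!\!\int_0^1\wh\alpha_\xi(\theta)\ov{\wh\alpha_\xi(\theta')}\sum_Q\Omega(Q)e\big(\theta'Q(v')-\theta Q(v)\big)\,d\theta\,d\theta'.
$$
The phase is linear in $(a,b,c)$. So the inner sum is a product of three sums of the shape $\sum_n\Delta(n/H)e(nt)$. Each of them is non-negative, by Poisson summation and the non-negativity of the Fourier transform of $\Delta$.

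We may thus bound the integral in absolute value by replacing $\wh\alpha_\xi$ with $1$. The result is the sum of $\Omega(Q)$ over the forms with $Q(v)=Q(v')=0$. Consequently
$$
\sum_Q\Omega(Q)\Big|\sum_{v\in\CV}\alpha_\xi(Q(v))\Big|^2\le\sum_Q\Omega(Q)\,\#\{v\in\CV\mid Q(v)=0\}^2.
$$
A non-zero form has at most two zeros in $\BP$. So the right side is at most $|\CV|^2+2\sum_{v\in\CV}R(v)$, where $R(v)$ counts the forms $Q\ne0$ with $\Omega(Q)\neq0$ and $Q(v)=0$.

\emph{Step 4: counting.} Let $v=(x,y)\in\CV$. As $v$ is primitive, a form counted by $R(v)$ factors as
$$
Q(u_1,u_2)=(yu_1-xu_2)(ru_1+su_2),\qquad (r,s)\in\BZ^2\setminus\{0\}.
$$
Then $(a,b,c)=(yr,\,ys-xr,\,-xs)$, and
$$
(Ax^2+Cy^2)\Big(\frac{r^2}A+\frac{s^2}C\Big)=b^2-2ac+\frac CAa^2+\frac ACc^2\le80X.
$$
Thus $|r|\ll\sqrt{AX/Y}$ and $|s|\ll\sqrt{CX/Y}$. Since $A\le C$ and $(r,s)\ne0$, we get $R(v)\ll X^{3/2}/Y+X/\sqrt{AY}$. Hence
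$$
S_A\ll\frac A{\sqrt X}\Big(1+\frac Y{\sqrt X}\Big)\Big(1+\frac Y{\sqrt X}+\frac{X^{3/2}}Y+\frac X{\sqrt{Y}}\Big).
$$
The sum of $\frac{A}{\sqrt X}(1+\frac{Y}{\sqrt X})$ over the powers of two $A\le\min(\sqrt X,c_2Y)$ is $O(Y/\sqrt X)$. Therefore
$$
\sum_AS_A\ll\frac Y{\sqrt X}+\frac{Y^2}X+X+\sqrt{XY}\ll X+\frac{Y^2}X. \qedhere
$$
\end{proof}

\section{Central derivatives}

This section bounds Galois averages of $L'(1,E,\chi)$ from below. We decompose the derivative in \S3.1--3.2 and remove a thin set of fields in \S3.3. The lowest and middle ranges are treated in \S3.4 and \S3.5, and the estimates are combined in \S3.6.

\subsection{Setup}

Throughout the section, $X$ is sufficiently large in terms of $E$, and
$$
\CL=\log X,\qquad T=\CL^{1/20},\qquad\Theta(X)=\{K\in\Theta\mid X<D\le2X\}.
$$
Let $\phi(z)=\sum_{n\ge1}\lambda(n)\sqrt n\,e(nz)$ be the newform attached to $E$. Then $|\lambda(n)|\le\tau(n)$, and $|\phi(z)|\ll1/\mathrm{Im}\,z$ on the upper half plane.

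For $K\in\Theta$ and $\chi\in\wh\Cl_K$, we have
$$
L(1+s,E,\chi)=L^{(N)}(1+2s,\eta)\sum_{\fb}\frac{\chi(\fb)\lambda(\Nm\fb)}{(\Nm\fb)^{1/2+s}},
$$
where $\fb$ runs over the non-zero integral ideals. By Rankin--Selberg theory, the function
$$(ND/4\pi^2)^s\,\Gamma(1+s)^2L(1+s,E,\chi)$$
is entire, odd and bounded in vertical strips (\cite[Ch.~IV]{GZ}, \cite{Ja}). Integrate it against $ds/s^2$ on the lines $\mathrm{Re}\,s=\pm1$, and write $\fb=(x)\fa$ with $\fa$ primitive. This gives
\begin{equation}\label{afe}
L'(1,E,\chi)=2\psum_{\fa}\chi(\fa)\,c_K(\Nm\fa),
\end{equation}
where
$$
c_K(a)=\sum_{\substack{m,x\ge1\\(m,N)=1}}\frac{\eta(m)\lambda(ax^2)}{mx\sqrt a}\,V\Big(\frac{4\pi^2am^2x^2}{ND}\Big),\qquad
V(y)=\frac1{2\pi i}\int_{(1)}\Gamma(1+s)^2y^{-s}\frac{ds}{s^2}.
$$
Note that $L'(1,E,\chi)$ is real. Shifting the contour shows that, for $j=0,1,2$,
$$
y^jV^{(j)}(y)\ll V_0(y):=\big(1+\log^+(1/y)\big)(1+y)^{-3}.
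$$

Let $Y$ run over $1,2,4,\dots$. Fix a smooth $w$ with values in $[0,1]$ and support in $[1/2,2]$ such that $\sum_Yw(u/Y)=1$ for $u\ge1$. Define functions on $\Cl_K$ by
$$
F_Y(\sigma)=\psum_{\fa\in\sigma}c_K(\Nm\fa)\,w(\Nm\fa/Y),
$$
$$
\Flow=\sum_{Y\le e^T}F_Y,\qquad\Fmid=\sum_{e^T<Y\le Xe^{-T}}F_Y,\qquad\Ftop=\sum_{Y>Xe^{-T}}F_Y.
$$
Then \eqref{afe} reads
\begin{equation}\label{decomp}
\tfrac12L'(1,E,\chi)=\wh\Flow(\chi)+\wh\Fmid(\chi)+\wh\Ftop(\chi).
\end{equation}

\subsection{Dyadic pieces}

Here we apply the results of \S2 to $F_Y$.

\begin{lem}\label{dyadic}
For every $Y$,
$$
\Big(\sum_{K\in\Theta(X)}\|F_Y\|_2^2\Big)^{1/2}\ll\sqrt X\,\big(1+\log^+(X/Y)\big)^5(1+Y/X)^{-2}.
$$
For $K\in\Theta(X)$ and $Y\le X$, we also have $\|F_Y\|_\infty\ll\CL^B\big(Y^{-1/4}+\sqrt{Y/X}\big)$.
\end{lem}

\begin{proof}
Put $\nu(x)=\tau(x^2)\sum_{d\mid x}d^{-1/2}$. This function is multiplicative, with $\nu(\ell)=3+O(\ell^{-1/2})$ at primes $\ell$. So $\sum_{mx\le z}\nu(x)/mx\ll(\log2z)^4$, and dyadic summation gives
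\begin{equation}\label{mx}
\sum_{m,x\ge1}\frac{\nu(x)}{mx}V_0(m^2x^2y)\ll\big(1+\log^+(1/y)\big)^5(1+y)^{-3}\qquad(y>0).
\end{equation}
In particular $c_K(a)\ll\CL^5\tau(a)/\sqrt a$. The second assertion now follows from Lemma \ref{divisor}.

For the first, write
$$
F_Y(\sigma)=\sum_{\substack{m,x\ge1\\(m,N)=1}}\frac{\eta(m)}{mx}\psum_{\fa\in\sigma}\alpha_x(\Nm\fa)\,g_{K,m,x}(\Nm\fa/Y).
$$
Here $\alpha_x(n)=Y^{-1}\sqrt n\,\lambda(nx^2)e^{-2\pi n/Y}$ for $n\ge1$, $\alpha_x(n)=0$ for $n\le0$, and
$$
g_{K,m,x}(u)=u^{-1}e^{2\pi u}w(u)V(4\pi^2m^2x^2Yu/ND).
$$
The function $g_{K,m,x}$ and its second derivative are $O(V_0(m^2x^2Y/X))$. By the Hecke relations,
$$
\wh\alpha_x(\theta)=\frac1Y\sum_{d\mid x,\ (d,N)=1}\mu(d)\lambda(x^2/d)\sqrt d\;\phi\big(d(\theta+i/Y)\big)\ll\nu(x).
$$
Now apply Minkowski's inequality to the sum over $m,x$, then Proposition \ref{ms} to each term, and finally \eqref{mx} with $y=Y/X$.
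\end{proof}

Summing over $Y$, we obtain
\begin{equation}\label{l2}
\sum_{K\in\Theta(X)}\|\Ftop\|_2^2\ll XT^{12},\qquad
\sum_{K\in\Theta(X)}\big(\|\Flow\|_2^2+\|\Fmid\|_2^2\big)\ll X\CL^{12}.
\end{equation}
Likewise, for every $K\in\Theta(X)$,
\begin{equation}\label{sup}
\|\Fmid\|_\infty\le e^{-T/5}.
\end{equation}

\subsection{Exceptional fields}

We next specify the fields to which the argument applies.

\begin{defn}\label{good}
A field $K\in\Theta(X)$ is \emph{good} if the following conditions hold.
\begin{itemize}
\item[(G1)] $L(s,\eta)\ne0$ for $\mathrm{Re}\,s\ge9/10$ and $|\mathrm{Im}\,s|\le X^{1/10}$.
\item[(G2)] $\Pi_K:=\prod_{\ell\mid D}(1+2\ell^{-1/4})\le\CL^{1/200}$.
\item[(G3)] $\|\Ftop\|_2^2\le T^{12}\CL^{9/8}$ and $\|\Flow\|_2^2+\|\Fmid\|_2^2\le\CL^{12+9/8}$.
\end{itemize}
\end{defn}

\begin{lem}\label{thin}
All but $O(X\CL^{-9/8})$ fields in $\Theta(X)$ are good. For a good field,
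$$
L(1,\eta)\gg\frac1{\log\CL}\qquad\text{and}\qquad\frac{L'}L(1,\eta)\ll\log\CL.
$$
\end{lem}

\begin{proof}
The primitive Dirichlet $L$-functions of conductor at most $M$ have in total $O((M^2U)^{2/9}(\log MU)^{14})$ zeros with $\mathrm{Re}\,s\ge9/10$ and $|\mathrm{Im}\,s|\le U$ (\cite[Thm.~12.2]{Mo1}). So (G1) fails for $O(X^{1/2})$ fields.

Next, $\Pi_K^{400}=\sum_{d\mid D}\mu^2(d)\gamma(d)$ with $\gamma$ multiplicative and $0\le\gamma(\ell)\ll\ell^{-1/4}$. Its sum over $D\le2X$ is $O(X)$, so (G2) fails for $O(X\CL^{-2})$ fields. By \eqref{l2}, (G3) fails for $O(X\CL^{-9/8})$ fields.

The two bounds follow from (G1) by Littlewood's argument. The Borel--Carath\'eodory theorem gives $(L'/L)(s,\eta)\ll\CL$ for $\mathrm{Re}\,s\ge19/20$ and $|\mathrm{Im}\,s|\le X^{1/10}/2$. With $z=\CL^{20}$, a contour shift then yields
$$
-\frac{L'}L(s,\eta)=\sum_n\frac{\Lambda(n)\eta(n)}{n^s}e^{-n/z}+O(1)\qquad(1\le s\le2).
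$$
At $s=1$ this is $O(\log z)$. Integrating over $[1,2]$ gives $|\log L(1,\eta)|\le\log\log z+O(1)$.
\end{proof}

\subsection{Ideals of small norm}

This subsection extracts the main term from $\Flow$.

Write $\Flow=\Famb+\Fsp$, where $\Famb$ collects the ideals with $\fa=\ov\fa$. Then $\Fsp$ is supported on the set $\CB\subset\Cl_K$ of classes of primitive ideals $\fa\ne\ov\fa$ with $\Nm\fa\le2e^T$.

We use twice that a principal ideal of norm less than $D/4$ is generated by a rational integer. In particular, distinct primitive ideals of norm less than $\sqrt D/2$ lie in distinct classes.

\begin{prop}\label{low}
For good $K$ there is a number $\beta\gg1/\log\CL$ such that
\begin{enumerate}
\item $\wh\Famb(\chi)$ is positive and $\gg\beta\CL^{199/200}$ for every $\chi\in\wh\Cl_K$, and
\item $\|\Fsp\|_2^2\ll\beta^2\CL^2T^8$.
\end{enumerate}
\end{prop}

\begin{proof}
Put
$$
S(s)=\sum_{x\ge1}\frac{\lambda(x^2)}{x^{1+2s}}=\frac{L^{(N)}(1+2s,\mathrm{Sym}^2\phi)}{\zeta^{(N)}(2+4s)}\prod_{\ell\mid N}\Big(1-\frac{\lambda(\ell)^2}{\ell^{1+2s}}\Big)^{-1},
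$$
with the symmetric square in the unitary normalisation. The function $S$ is holomorphic and of polynomial growth for $\mathrm{Re}\,s\ge-1/8$ (\cite{Sh}). Moreover $S(0)>0$, since it is a positive multiple of the Petersson norm of $\phi$.

Comparing Euler factors gives $\sum_x\lambda(ax^2)x^{-1-2s}=S(s)\rho_s(a)$, with $\rho_s$ multiplicative. For $\ell\mid N$ we have $\rho_s(\ell^j)=\lambda(\ell)^j$. For $\ell\nmid N$ and $j\ge1$, with the convention $\lambda(\ell^{-1})=0$,
$$
\rho_s(\ell^j)=\frac{\lambda(\ell^j)-\lambda(\ell^{j-2})\ell^{-1-2s}}{1+\ell^{-1-2s}}.
$$
It follows that $|\rho_0(a)|\le\tau(a)$, that $\frac{d}{ds}\rho_s(a)|_{s=0}\ll\tau(a)\log a$, and that $\rho_s(a)\ll a^{1/8}$ for $\mathrm{Re}\,s\ge-1/8$.

By the definition of $V$,
$$
c_K(a)=\frac1{2\pi i}\int_{(1)}\Gamma(1+s)^2\Big(\frac{ND}{4\pi^2}\Big)^sL^{(N)}(1+2s,\eta)\,S(s)\,\frac{\rho_s(a)}{a^{1/2+s}}\,\frac{ds}{s^2}.
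$$
Move the contour to $\mathrm{Re}\,s=-1/8$. Burgess's bound (\cite{Bu}) and convexity give
$$L(3/4+it,\eta)\ll_\epsilon(1+|t|)D^{3/32+\epsilon},$$
so the new integral is $O(X^{-1/40})$.

Put $\beta=L^{(N)}(1,\eta)S(0)$. By Lemma \ref{thin}, $\beta\gg1/\log\CL$. Computing the residue at $s=0$ and using that lemma again, we find
\begin{equation}\label{ck}
c_K(a)=\frac\beta{\sqrt a}\Big(\rho_0(a)\log D+O\big(T\tau(a)\big)\Big)\qquad(a\le2e^T).
\end{equation}
The ideals contributing to $\Fsp$ lie in distinct classes. Hence
$$
\|\Fsp\|_2^2\ll\beta^2\CL^2\sum_{a\le2e^T}\frac{\tau(a)^3}a\ll\beta^2\CL^2T^8,
$$
which is (2).

The primitive ideals with $\fa=\ov\fa$ are the products of distinct ramified primes $\fl$, and $\chi(\fl)=\pm1$. Their norms are the squarefree divisors $d$ of $D$, and $\sum_d\tau(d)d^{-1/4}=\Pi_K$. The weight $\sum_{Y\le e^T}w(d/Y)$ lies in $[0,1]$ and equals $1$ for $d\le e^T/2$. Inserting \eqref{ck} and completing the sum over $d$, we get
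$$
\wh\Famb(\chi)=\beta\log D\prod_{\ell\mid D}\Big(1+\chi(\fl)\frac{\lambda(\ell)\sqrt\ell}{\ell+1}\Big)+O\big(\beta\,\Pi_K(T+\CL e^{-T/4})\big).
$$
The factor at $\ell$ is at least $(\sqrt\ell-1)^2/(\ell+1)$. This is positive for all $\ell$ and exceeds $(1+2\ell^{-1/4})^{-1}$ for large $\ell$. So the product is $\gg\Pi_K^{-1}$, and (1) follows from (G2).
\end{proof}

The function $\Fsp$ need not be small. It becomes small after Galois averaging because its support is sparse in every subgroup.

\begin{lem}\label{runs}
Every subgroup $J\subset\Cl_K$ satisfies $|J\cap\CB|\ll|J|\,T/\CL$.
\end{lem}

\begin{proof}
Put $y=2e^T$. We may suppose that $J$ contains the class of a primitive ideal $\fa\ne\ov\fa$ of norm at most $y$. Removing the ramified primes from $\fa$ leaves an ideal $\fa_0\ne(1)$ which is coprime to $\ov\fa_0$. The class of $\fa_0^2$ is that of $\fa^2$, so it lies in $J$. Choose an even power $\fb$ of $\fa_0$ with $y^2<\Nm\fb\le y^4$.

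Let $I\asymp\CL/T$ be the largest integer with $y^{4I+2}<D/4$. We claim that the subsets $(J\cap\CB)[\fb]^i$ of $J$, for $0\le i\le I$, are disjoint. This implies the lemma.

If the claim fails, then $\fa_1\ov\fa_2\fb^i$ is principal for some $1\le i\le I$ and some ideals $\fa_1,\fa_2$ of norm at most $y$. Its norm is less than $D/4$, so it is generated by a rational integer. It is then divisible by $\ov\fb$. As $\ov\fb$ is coprime to $\fb$, it divides $\fa_1\ov\fa_2$. This contradicts $\Nm\fb>y^2$.
\end{proof}

Call $Z\subset\wh\Cl_K$ \emph{Galois-stable} if it is stable under $\chi\mapsto\chi^j$ for all $j$ prime to $h$.

\begin{cor}\label{split}
Let $K$ be good and let $Z$ be Galois-stable, with $|Z|=\delta h>0$. Then
$$
\frac1{|Z|}\sum_{\chi\in Z}\wh\Fsp(\chi)\ll\beta\,\big(\delta^{-1}\CL\,T^9\log\CL\big)^{1/2}.
$$
\end{cor}

\begin{proof}
Let $W(\sigma)=|Z|^{-1}\sum_{\chi\in Z}\chi(\sigma)$, so that $\|W\|_2^2=\delta^{-1}$. The average in question is $\sum_{\sigma\in\CB}W(\sigma)\Fsp(\sigma)$.

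The sets of generators of the cyclic subgroups $J$ partition $\Cl_K$. By Galois-stability, $W$ is constant on each of these sets. There are $\varphi(|J|)\gg|J|/\log\CL$ generators of $J$. By Lemma \ref{runs}, a proportion $O(T\log\CL/\CL)$ of them lie in $\CB$. Hence
$$
\sum_{\sigma\in\CB}|W(\sigma)|^2\ll\frac{T\log\CL}{\delta\,\CL}.
$$
Now apply the Cauchy--Schwarz inequality and Proposition \ref{low}(2).
\end{proof}

\subsection{Characters of large order}

This subsection treats $\Fmid$. It is the only place where the order of the characters matters.

\begin{lem}\label{rankin}
For $n\le X$ and $z\ge1$, we have $\sum_{d\mid n,\ d>z}1/\varphi(d)\le\CL^Bz^{-1/\log\CL}$.
\end{lem}

\begin{proof}
With $\kappa=1/\log\CL$, the sum is at most $z^{-\kappa}\prod_{q\mid n}(1+O(q^{\kappa-1}))$, where $q$ runs over primes. Since $n$ has at most $2\CL$ prime factors,
$$\sum_{q\mid n}q^{\kappa-1}\le\sum_{j\le2\CL}j^{\kappa-1}\ll\log\CL. \qedhere$$
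\end{proof}

For a subgroup $\CA\subset\wh\Cl_K$, let $\CA^*$ be the set of its elements of maximal order. This set is Galois-stable. If $\CA$ is generated by $\chi$, then $\CA^*$ is the Galois orbit of $\chi$. Put
$$k=\exp(2\CL^{1/25}).$$

\begin{lem}\label{mid}
If $K$ is good and $[\wh\Cl_K:\CA]\le k$, then $\big|\sum_{\chi\in\CA^*}\wh\Fmid(\chi)\big|\le|\CA^*|$.
\end{lem}

\begin{proof}
The group $\CA$ is dual to $G=\Cl_K/\CA^\perp$, and $|\CA^\perp|\le k$. Let $n$ be the exponent of $G$. For each prime $q\mid n$, the subgroup $U_q=G^{n/q}$ is an elementary $q$-group, of order $b_q\ge q$ say. A character of $G$ lies in $\CA^*$ exactly when it is non-trivial on every $U_q$.

Let $W(\sigma)$ be the average of $\chi(\sigma)$ over $\CA^*$. It factors over the Sylow components $\sigma_q$ of the image of $\sigma$ in $G$. By orthogonality, the factor at $q$ is $1$ if $\sigma_q=1$, is $-1/(b_q-1)$ if $\sigma_q\in U_q\setminus\{1\}$, and is $0$ otherwise.

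The support of $W$ thus splits according to the squarefree divisor $d$ of $n$ which is the order of $\sigma$ in $G$. The part belonging to $d$ has at most $k\,b(d)$ elements, and $|W|=1/b(d)$ on it, where
$$b(d)=\prod_{q\mid d}(b_q-1)\ge\varphi(d).$$
Treating $d\le z$ trivially and $d>z$ by the Cauchy--Schwarz inequality, we obtain
$$
\Big|\sum_\sigma W(\sigma)\Fmid(\sigma)\Big|\le kz\,\|\Fmid\|_\infty+\Big(k\sum_{d\mid n,\ d>z}\frac1{\varphi(d)}\Big)^{1/2}\|\Fmid\|_2.
$$
Take $z=e^{T/10}$, and note that $\log k$ and $\log\CL$ are both $o(T/\log\CL)$. The first term is $o(1)$ by \eqref{sup}. The second is $o(1)$ by Lemma \ref{rankin} and (G3).
\end{proof}

\subsection{Non-vanishing}

We can now prove the main analytic result.

\begin{thm}\label{average}
Let $K\in\Theta(X)$ be good. Let $Z\subset\wh\Cl_K$ be a disjoint union of sets $\CA^*$, each $\CA$ being a subgroup of index at most $k$. If $|Z|\ge\frac12h\CL^{-1/4}$, then
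$$
\frac1{|Z|}\sum_{\chi\in Z}L'(1,E,\chi)\ge\CL^{99/100}.
$$
\end{thm}

\begin{proof}
Write $|Z|=\delta h$, so that $\delta^{-1/2}\ll\CL^{1/8}$. We average \eqref{decomp} over $Z$, with $\Flow=\Famb+\Fsp$.
\begin{itemize}
\item By Proposition \ref{low}(1), $\Famb$ contributes a positive amount $\gg\beta\CL^{199/200}$.
\item By Corollary \ref{split}, $\Fsp$ contributes $O(\beta\CL^{17/20}\log\CL)$.
\item By Lemma \ref{mid}, $\Fmid$ contributes at most $1$ in absolute value.
\item By the Cauchy--Schwarz inequality and (G3), $\Ftop$ contributes in absolute value at most
$$\delta^{-1/2}\|\Ftop\|_2\ll\CL^{1/8+3/10+9/16}=\CL^{79/80}.$$
\end{itemize}
Since $\beta\gg1/\log\CL$, the first contribution dominates the others and is much larger than $\CL^{99/100}$.
\end{proof}

\section{Heegner points}

In \S4.1 we state the results that convert non-vanishing into arithmetic information. In \S4.2 we bound the set of primes at which many Heegner points are divisible.

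\subsection{Tate--Shafarevich groups}

The following theorem is known.

\begin{thm}\label{GZK}
Let $K\in\Theta$ and $\chi\in\wh\Cl_K$.
\begin{enumerate}
\item If $L'(1,E,\chi)=0$, then $L'(1,E,\chi^j)=0$ for all $j$ prime to $h$.
\item If $L'(1,E,\chi)\ne0$, then $\chi$ is minimal.
\end{enumerate}
\end{thm}

Part (1) is a consequence of the Gross--Zagier formula (\cite[Ch.~V]{GZ}, and \cite[\S1.3]{YZZ} in general). Part (2) combines that formula with Kolyvagin's method, as extended by Bertolini--Darmon (\cite{BD}) and Nekov\'a\v r (\cite[Thm.~3.2]{Ne}). Nekov\'a\v r works over the field cut out by $\chi$. One passes to $H_K$ by restriction and corestriction, since the $n$-torsion of a Tate--Shafarevich group is finite for every $n$.

For the rest of the section, suppose that every prime dividing $N$ splits in $K$. Fix a modular parametrisation $X_0(N)\to E$ sending $\infty$ to $0$. Let $P\in E(H_K)$ be the image of a Heegner point of conductor one, and let $M=E(H_K)/E(H_K)_{\mathrm{tor}}$. Put
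$$
P_\chi=\sum_{\sigma\in\Cl_K}P^\sigma\otimes\chi(\sigma)^{-1}\in M\otimes\BZ[\chi].
$$
By the explicit Gross--Zagier formula (\cite[Thm.~1.1]{CST}), $P_\chi\ne0$ if and only if $L'(1,E,\chi)\ne0$.

Let $\Sigma_E$ consist of the primes dividing $6N$, the primes dividing the order of a geometric component group of $E$, and the primes $p$ at which the $p$-adic representation of $E$ is not surjective. This set is finite by Serre's open image theorem.

\begin{thm}\label{Kol}
Let $p\notin\Sigma_E$ and $p\nmid hD$. If $P_\chi\notin\fp_\chi(M\otimes\BZ[\chi])$, then $\chi$ is $p$-minimal.
\end{thm}

This is the case of \cite[7.5.3 and 7.6.5]{Ne} in which all the auxiliary constants vanish; see \cite[Prop.~3.16]{BHT} and its proof. That proposition takes $D$ large in terms of $p$ only in order to control the image of the $p$-adic representation over $H_K$. Here this is automatic. Since $(D,Np)=1$, the field $H_K\cap\BQ(E[p^\infty])$ is unramified at every prime, and so equals $\BQ$.

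\subsection{$p$-indivisibility}

Let $n_p$ be the number of characters of $\Cl_K$ which are minimal but not $p$-minimal.

\begin{prop}\label{index}
If $D$ is sufficiently large in terms of $E$, then
$$
\sum_{p\notin\Sigma_E,\ p\nmid hD}n_p\log p\le2h\log D.
$$
\end{prop}

\begin{proof}
Let $\Gamma\subset M$ be generated by the $P^\sigma$. Its rank $r$ is the number of $\chi$ with $P_\chi\neq0$, that is, the number of minimal characters. Let $\Gamma'=M\cap\BQ\Gamma$. We regard both as lattices for the N\'eron--Tate height $\hat h$.

The $j$-invariant of the Heegner point is an algebraic integer whose conjugates are $O(e^{\pi\sqrt D})$. Comparing heights on $X_0(N)$ gives $\hat h(P)\ll\sqrt D$. By Hadamard's inequality,
$$\mathrm{covol}(\Gamma)\le\big(O(D^{1/4})\big)^r.$$
By Masser's theorem (\cite{Ma}), a non-torsion point of $E$ of degree at most $d$, where $d\ge2$, has height $\gg d^{-3}(\log d)^{-2}$. So the non-zero vectors of $\Gamma'$ have length $\gg h^{-2}$. As $r\le h$, Minkowski's theorem gives $\mathrm{covol}(\Gamma')\ge(c\,h^{-5/2})^r$ for some $c>0$ depending only on $E$. Hence $[\Gamma':\Gamma]\le D^{2h}$ for large $D$.

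Let $p\notin\Sigma_E$ and $p\nmid hD$. The image $\ov\Gamma$ of $\Gamma$ in $\Gamma'/p\Gamma'\subset M/pM$ has dimension at least $r-\ord_p[\Gamma':\Gamma]$.

Since $p\nmid h$, the algebra $\ov\BF_p[\Cl_K]$ is a product of copies of $\ov\BF_p$, indexed by the reductions of the characters $\chi$. The module $\ov\Gamma\otimes\ov\BF_p$ is generated by $P$. So its dimension is the number of $\chi$ with $P_\chi\notin\fp_\chi(M\otimes\BZ[\chi])$. By Theorem \ref{Kol}, we conclude that $n_p\le\ord_p[\Gamma':\Gamma]$. Multiply by $\log p$ and sum over $p$.
\end{proof}

\section{Main results}

It remains to assemble the results of \S3 and \S4. Let $X$ run over the powers of two. Let $\CE$ consist of the fields in the sets $\Theta(X)$ which are not good, together with all fields whose discriminant is below a sufficiently large bound depending on $E$. By Lemma \ref{thin}, $\CE$ is thin. In the proofs below, $K\in\Theta(X)\setminus\CE$.

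\begin{proof}[Proof of Theorem \ref{main1}]
(1). Let $Z$ be the set of non-minimal characters of order at least $h/k$. By Theorem \ref{GZK}, $L'(1,E,\chi)$ vanishes on $Z$, and $Z$ is a disjoint union of Galois orbits. Each orbit is of the form $\CA^*$ with $\CA$ cyclic of index at most $k$. Theorem \ref{average} therefore forces
$$|Z|<\tfrac12h\CL^{-1/4}\le h(\log D)^{-1/4}.$$
Since $\exp((\log D)^{1/25})\le k$, this proves (1).

(2). Let $Z=(\wh\Cl_K)^*$. Then $|Z|\ge\varphi(h)\gg h/\log\CL$, so Theorem \ref{average} gives
$$
\sum_{\chi\in Z}L'(1,E,\chi)\gg h\,\CL^{99/100}/\log\CL.
$$
By \eqref{decomp} and (G3), $\sum_\chi L'(1,E,\chi)^2\ll h\CL^{105/8}$. By the Cauchy--Schwarz inequality, the number of $\chi\in Z$ with $L'(1,E,\chi)\neq0$ is
$$
\gg h\,\CL^{99/50-105/8}(\log\CL)^{-2}.
$$
As $105/8-99/50<12$, this exceeds $h(\log D)^{-12}$. These characters are minimal by Theorem \ref{GZK}.
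\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $n$ be the exponent of $\Cl_K$, and suppose that $h/n\le\exp((\log D)^{1/26})$. A character of order less than $h\exp(-(\log D)^{1/25})$ has order $n/d$, where $d\mid n$ and
$$d>z:=\exp(\tfrac12\CL^{1/25}).$$
The characters of order dividing $n/d$ form a subgroup of index at least $d$. By Lemma \ref{rankin}, the number of characters of such small order is at most
$$
h\sum_{d\mid n,\ d>z}\frac1d\le h\,\CL^Bz^{-1/\log\CL}\ll h\,\CL^{-1}.
$$
Together with Theorem \ref{main1}(1), this gives \eqref{density}.

Now suppose that $\CF(h)\ll h(\log2h)^A$. We show that the fields whose class group is not nearly cyclic form a thin set. Write $h=sm$ with $s$ squarefull, $m$ squarefree and $(s,m)=1$. Then $\Cl_K$ has a cyclic subgroup of order $m$. So if $X<D\le2X$ and $\Cl_K$ is not nearly cyclic, then $s>s_0:=\exp(\CL^{1/26})$.

The sum of $1/s$ over squarefull $s>s_0$ is $O(s_0^{-1/2})$. Since $h\ll\sqrt X\CL$, there are $O(\sqrt X\CL s_0^{-1/2})$ possible values of $h$. By hypothesis, each is the class number of $O(\sqrt X\CL^{A+1})$ fields. The total is $O(X\CL^{A+2}s_0^{-1/2})=O(X\CL^{-2})$, as required.
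\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
There are $O(\log D)$ primes which lie in $\Sigma_E$ or divide $hD$. By Proposition \ref{index}, for any $\delta>0$ at most $3\delta^{-1}\log D$ of the other primes satisfy $n_p>\delta h$. For (1), take $\delta=\frac12(\log D)^{-12}$ and use Theorem \ref{main1}(2). For (2), take $\delta=(\log D)^{-1/4}$ and use \eqref{density}.
\end{proof}

\end{document}
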